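\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\la{\lambda}
\def\al{\alpha}
\def\ka{\kappa}
\def\vt{\vartheta}
\def\vac{\mathbf{1}}
\def\bt{\boxtimes}
\def\ot{\otimes}
\def\B{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\OO{\mathcal{O}}
\def\Y{\mathcal{Y}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
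\newcommand{\Oord}{\mathcal{O}_{\ell,\mathrm{Ord}}}
\newcommand{\Lh}[1]{\hat{L}_\ell(#1)}

\begin{document}

\title[The Kazhdan--Lusztig correspondence via link invariants]{The Kazhdan--Lusztig correspondence at admissible levels in all types via link invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra of any type and let $\ell$ be an admissible level. We prove that the category $\Oord$ of ordinary $L_\ell(\g)$-modules is ribbon equivalent to the semisimplified tilting category of $U_q(\g)$, by an equivalence that preserves highest weights. This is the conjecture of Creutzig--Huang--Yang. In the non-simply laced types it had been obtained only under the hypothesis of a Kazhdan--Lusztig equivalence at a negative rational level, which we do not use. The main new ingredient is a general recognition theorem: a modular category, and more generally a graded ribbon fusion category with no nontrivial transparent simple object of degree zero, is determined by its invariants of colored links. We compute the link invariants of $\Oord$ as limits from irrational levels. As an application, we determine all pairs $(\g,\ell)$ for which $\Oord$ is modular.
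\end{abstract}

\maketitle

\section{Introduction}

A simple Lie algebra $\g$ gives rise to braided tensor categories through its affine Lie algebra $\hat\g$ and through its quantum group $U_q(\g)$. The two constructions are linked by the Knizhnik--Zamolodchikov (KZ) equations. Drinfeld identified them over formal power series \cite{Dr90}. Kazhdan and Lusztig did so at irrational shifted levels and, for simply laced $\g$, at most negative rational ones \cite{KL}. Finkelberg deduced a correspondence at positive integral levels, with a few exceptions \cite{F96}; see \cite{Pi26} for another approach to these levels.

At an admissible level $\ell$, the category $\Oord$ of ordinary modules over the simple affine vertex operator algebra (VOA) $L_\ell(\g)$ is finite and semisimple \cite{A16}. Creutzig, Huang and Yang gave it a braided tensor structure, and conjectured that it is equivalent to the semisimplified tilting category of $U_q(\g)$ \cite[Conjecture~1.3]{CHY18}. Its rigidity was proved by Creutzig for simply laced $\g$ \cite{Cre19}, and follows in general from the work of Etingof and Penneys \cite{EP24}.

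Liu and Wang proved the conjecture in type $A$ by means of the Kazhdan--Wenzl theorem \cite{LW1}; see also \cite{CGY26}. In a second paper they proved it in types $A$, $D$ and $E$ by a version of Finkelberg's method \cite[Theorem~B]{LW2}. In types $B$, $C$, $F_4$ and $G_2$, their result \cite[Theorem~C]{LW2} is conditional. It assumes the Kazhdan--Lusztig equivalence at the level $-\ell-2h^\vee$, and they announce a proof of this assumption, and hence of the full conjecture, in a forthcoming paper.

Here we prove the conjecture unconditionally, by one argument for all types and all admissible levels. We need no Kazhdan--Lusztig equivalence at a rational level, and no prior knowledge of the fusion rules or the rigidity of $\Oord$. The argument also gives more than the conjecture: it characterizes $\Oord$, and every modular category, by numerical link invariants.

\subsection{The main theorem and consequences}
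Let $h$, $h^\vee$ and $r^\vee$ be the Coxeter, dual Coxeter and lacing numbers of $\g$. Let $P\supseteq Q$ be the weight and root lattices, and let $(\cdot\mid\cdot)$ be the invariant form for which long roots have square length $2$. Write
\[
\ka_0=\ell+h^\vee=\frac pv,\qquad p,v\in\Z_{\geq1},\quad\gcd(p,v)=1.
\]
If $\gcd(v,r^\vee)=1$, we call $\ell$ {\bf principal}, let $\vt$ be the highest root, and put $k=p-h^\vee$. Otherwise we call $\ell$ {\bf coprincipal}, let $\vt$ be the highest short root, and put $k=p-h$. The level is admissible when $k\geq0$. In that case the simple objects $\Lh\la$ of $\Oord$ are indexed by
\[
P^k_+=\{\la\in P_+:(\la\mid\vt^\vee)\leq k\}.
\]

Let $q=e^{\pi i/(r^\vee\ka_0)}$, and let $\CC(\g,q)$ be the semisimplified tilting category of $U_q(\g)$. Its simple objects $L_q(\la)$ are indexed by the same set. We use the braiding whose Cartan factor is $e^{\pi i(\la\mid\mu)/\ka_0}$ on a pair of weights $\la,\mu$.

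\begin{thmalph}[Theorem~\ref{thm:main}]\label{thm:A}
For every simple Lie algebra $\g$ and every admissible level $\ell$, there is a ribbon equivalence
\[
F:\Oord\xrightarrow{\simeq}\CC(\g,q),\qquad F(\Lh\la)\cong L_q(\la)\quad(\la\in P^k_+).
\]
Moreover, up to ribbon equivalence preserving the labels, $\Oord$ is the only ribbon fusion category that has simple objects labeled by $P^k_+$, is graded by the classes of the labels in $P/Q$, and has the colored link invariants of $U_q(\g)$.
\end{thmalph}

In place of the type $A$ recognition theorem of \cite{LW1}, we prove one that involves no Lie theory.

\begin{thmalph}[Theorem~\ref{thm:recognition}]\label{thm:B}
Let $\B$ and $\B'$ be modular categories over $\C$, with simple objects $X_i$ and $X'_i$ indexed by a set $I$. Suppose that they assign the same invariant to every $I$-colored framed oriented link. Then there is a ribbon equivalence $\B\to\B'$ sending each $X_i$ to $X'_i$.

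The same holds for ribbon fusion categories with a common grading by an abelian group, provided that the unit is the only transparent simple object of degree zero.
\end{thmalph}

Modular categories are not determined by their modular data \cite{MS21}, and further link invariants were proposed in \cite{BDG19} to tell them apart. Luo and Tian recently showed that links with at most two components are not enough \cite{LT26}. To our knowledge, it was not known that all links together are enough.

Theorem~\ref{thm:A} also extends the modularity criterion of \cite{LW1} to all types. By Corollary~\ref{coro:modularity}, the category $\Oord$ is modular exactly in the following cases:
\begin{itemize}
\item $\ell$ is principal and $\gcd(v,|P/Q|)=1$;
\item $\ell$ is coprincipal, and $\g$ has type $F_4$ or $G_2$, or type $B_n$ with $n$ odd and $v\equiv2\pmod4$.
\end{itemize}

\subsection{Main ideas of the proof}
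At an irrational shifted level $\ka$ the correspondence is known, and we let $\ka$ tend to $\ka_0$. The equivalence itself may have poles at $\ka_0$, so we pass to the limit only in the link invariants. A link diagram consists of crossings, cups and caps, and each of these acts on the KZ solutions given by correlation functions. Crossings act by monodromy, and cups act by taking a leading coefficient; both depend continuously on $\ka$. A cap colored by $\la$ can have a pole only if the universal affine VOA has a singular vector of positive degree whose weight occurs as a highest weight in $L(\la)\ot L(\la)^*$. For $\la\in P^k_+$ this never happens. Section~\ref{sec:links} concludes that $\Oord$ and $\CC(\g,q)$ have the same link invariants. Deformation of the level goes back to \cite{KL}, and the vacuum channel is described as a limit from generic levels, under additional conditions, in \cite[Proposition~9.8]{LW2}.

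In Section~\ref{sec:recognition} we regard the associator and the braiding of a fusion category as a point in a representation of a product of general linear groups. The orbit of this point is closed, so it is determined by the invariant polynomials. This use of invariant theory is due to Hagge and Titsworth \cite{HT15}. We then show that every invariant polynomial is a linear combination of link invariants. Indeed, such a polynomial is built by contracting indices, and each contraction can be replaced by a loop carrying the Kirby color, as in the chain-mail construction of Roberts \cite{Rob95}.

Finally, $\CC(\g,q)$ need not be modular. In Section~\ref{sec:main} we check that its grading by $P/Q$ separates the unit from the other transparent simple objects, so that Theorem~\ref{thm:B} applies.

\section{Preliminaries}\label{sec:prelim}
We work over $\C$, and all functors are $\C$-linear.

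\subsection{Affine VOAs at admissible levels}
We identify a Cartan subalgebra $\h$ with $\h^*$ by $(\cdot\mid\cdot)$. Let $\Delta$ be the root system, $W$ the Weyl group and $\rho$ the Weyl vector, and put $\al^\vee=2\al/(\al\mid\al)$ for $\al\in\Delta$. The coroot and coweight lattices satisfy
\begin{equation}\label{eq:lattices}
r^\vee Q\subseteq Q^\vee\subseteq Q,\qquad r^\vee P\subseteq P^\vee\subseteq P.
\end{equation}
For $\la\in P_+$, let $L(\la)$ be the irreducible $\g$-module of highest weight $\la$, and define $\la^*$ by $L(\la^*)\cong L(\la)^*$.

Fix an admissible level $\ell$, with $\ka_0,p,v,\vt,k$ as in the introduction. In both the principal and the coprincipal case, $k=p-1-(\rho\mid\vt^\vee)$. Put
\[
Q_\ell=Q^\vee\ \text{ if $\ell$ is principal},\qquad Q_\ell=Q\ \text{ if $\ell$ is coprincipal}.
\]

\begin{lm}\label{lm:alcove}
If $\nu\in P_+$ is nonzero and $\nu+\rho\in W\rho+pQ_\ell$, then $(\nu\mid\vt^\vee)\geq2k+2$.
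\end{lm}
\begin{proof}
Write $\nu+\rho=w\rho+p\gamma$. Then $\gamma\neq0$, because $\rho$ is the only dominant element of $W\rho$. The $W$-invariant norm $\|x\|=\max_{w'\in W}(w'x\mid\vt^\vee)$ equals $(x\mid\vt^\vee)$ when $x$ is dominant. Now $\vt$ is the short dominant root of a root system with root lattice $Q_\ell$, namely $\Delta^\vee$ or $\Delta$. It is therefore the least nonzero dominant element of $Q_\ell$ in the dominance order, and $\|\gamma\|\geq(\vt\mid\vt^\vee)=2$. Hence
\[
2p\leq\|p\gamma\|\leq\|\nu+\rho\|+\|\rho\|=(\nu\mid\vt^\vee)+2(p-1-k).\qedhere
\]
\end{proof}

Write $\xi(m)=\xi\ot t^m\in\hat\g$ for $\xi\in\g$. As a graded $\g$-module, the universal affine VOA $V^{\ka-h^\vee}(\g)$ is
\[
N=U(t^{-1}\g[t^{-1}])=\bigoplus_{d\geq0}N(d)
\]
for every $\ka$. The operators $\xi(m)$ on $N$ depend polynomially on $\ka$.

\begin{lm}\label{lm:no-singular}
Let $\la\in P^k_+$ and $d\geq1$, and let $a:L(\la)\ot L(\la^*)\to N(d)$ be a $\g$-homomorphism. Suppose that, at $\ka=\ka_0$, we have $\xi(m)\circ a=0$ for all $\xi\in\g$ and $m\geq1$. Then $a=0$.
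\end{lm}
\begin{proof}
Otherwise the image of $a$ contains a singular vector of $V^\ell(\g)$ of some weight $\nu\in P_+$ with $\nu\leq\la+\la^*$. Thus $(\nu\mid\vt^\vee)\leq2k$. The Sugawara formula gives $d=(\nu\mid\nu+2\rho)/2\ka_0$, so $\nu\neq0$.

By the Kac--Kazhdan theorem \cite{KK79}, the weight $\nu+\rho$ is obtained from $\rho$ by reflections in integral real roots $\al+n\delta$. Such a reflection acts on $P$ by $x\mapsto s_\al x-m\al$, where $m=nr_\al p/v\in\Z$ and $r_\al=2/(\al\mid\al)$. As $\gcd(p,v)=1$, we have $m\al\in pQ$. In the principal case $v$ divides $n$, so $m\al\in p\Z\al^\vee$. Therefore $\nu+\rho\in W\rho+pQ_\ell$, which contradicts Lemma~\ref{lm:alcove}.
\end{proof}

\subsection{Huang--Lepowsky--Zhang tensor products}
From now on, $\ka$ denotes either $\ka_0$ or a positive irrational number. Let $V_\ka=L_{\ka-h^\vee}(\g)$. Let $M_\la$ be the irreducible $\hat\g$-module of level $\ka-h^\vee$ with bottom degree $L(\la)$. Its conformal weight
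\[
h_\la=\frac{(\la\mid\la+2\rho)}{2\ka}
\]
is positive unless $\la=0$, and its contragredient is $M_{\la^*}$.

Put $\OO_{\ka_0}=\Oord$. By \cite{A16}, it consists of the finite direct sums of the modules $M_\la=\Lh\la$ with $\la\in P^k_+$. For irrational $\ka$, all Weyl modules are irreducible, and we let $\OO_\ka$ consist of the finite direct sums of the $M_\la$ with $\la\in P_+$.

The theory of \cite{HLZ} makes $\OO_\ka$ a braided tensor category, with product $\bt$, unit $M_0=V_\ka$ and twist $\theta=e^{2\pi iL(0)}$. This is proved in \cite{CHY18} for $\ka=\ka_0$ and in \cite{Zh08,H17} for irrational $\ka$. We write $\Y$ for the canonical intertwining operator from any pair of modules to their tensor product, and we use the real logarithm at positive arguments. The right unit, the braiding and the associator are characterized by
\begin{align}
\Y(u,x)\vac&\longmapsto e^{xL(-1)}u,\label{eq:unit}\\
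\Y(u,x)u'&\longmapsto e^{xL(-1)}\Y(u',e^{\pi i}x)u,\label{eq:braiding}\\
\Y(u,y)\Y(u',y')u''&\longmapsto\Y(\Y(u,y-y')u',y')u''\qquad(y>y'>y-y'>0).\label{eq:assoc}
\end{align}
For $u$ in the bottom degree and $\xi\in\g$, the commutator formula reads
\begin{equation}\label{eq:commutator}
[\xi(m),\Y(u,x)]=x^m\Y(\xi u,x),\qquad m\in\Z.
\end{equation}

\subsection{Ribbon categories and link invariants}\label{subsec:ribbon}
Our references are \cite{BK01,EGNO,Tur94}. An {\bf $I$-colored link} is a framed oriented link in $\R^3$ with an element of $I$ attached to each component. A ribbon category $\B$ with $\End(\vac)=\C$ and objects $(X_i)_{i\in I}$ assigns to such a link $L$ a number $\langle L\rangle_\B$. It is computed by presenting $L$ as a composite of tensor products of identities, braidings, twists, the inverses of these, coevaluations $\vac\to X_i\bt X_i^*$ and evaluations $X_i^*\bt X_i\to\vac$ \cite[Chapter~I]{Tur94}. It is preserved by ribbon functors and does not depend on the choice of duals.

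Let $\B$ be a ribbon fusion category with simple objects $X_i$. Denote by $d_i$ the dimension of $X_i$, and put $S_{ij}=\tr(c_{X_j,X_i}c_{X_i,X_j})$. These are the invariants of the unknot and the Hopf link. An object is {\bf transparent} if its double braiding with every object is the identity. The category is modular if and only if $\vac$ is its only transparent simple object.

\begin{lm}[{\cite[Theorem~2.3]{ENO05}, \cite[Section~2]{Mu03}}]\label{lm:S}
The numbers $d_i$ and $D=\sum_id_i^2$ are nonzero. For each $i$, the map $\chi_i:[X_j]\mapsto S_{ij}/d_i$ is a character of the fusion ring. The object $X_i$ is transparent if and only if $\chi_i$ is the dimension character.
\end{lm}

A {\bf grading} of $\B$ by an abelian group $\Gamma$ is a map $\deg:I\to\Gamma$ such that $\deg m=\deg i+\deg j$ whenever $X_m$ occurs in $X_i\bt X_j$.

\subsection{Quantum group categories}
Put $q_\ka=e^{\pi i/(r^\vee\ka)}$, so that $q=q_{\ka_0}$. The finite-dimensional type~$1$ modules over Lusztig's quantum group $U_{q_\ka}(\g)$ form a ribbon category. We take the $R$-matrix with Cartan factor $e^{\pi i(\la\mid\mu)/\ka}$. The twist then acts on the Weyl module of highest weight $\la$ by $e^{2\pi ih_\la}$. For a $P_+$-colored link $L$, let $J_L(\ka)$ be the invariant obtained by coloring with Weyl modules.

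\begin{lm}[\cite{Lus93,AP95,Saw06}]\label{lm:QG}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item There is an integer $n\geq1$ such that each $J_L(\ka)$ is a Laurent polynomial in $e^{\pi i/(n\ka)}$ with coefficients independent of $\ka$. In particular, $J_L$ is continuous in $\ka$.
\item The quotient $\CC(\g,q)$ of the tilting category by the negligible morphisms is a ribbon fusion category. Its simple objects are the images $L_q(\la)$ of the Weyl modules with $\la\in P^k_+$. Hence $\langle L\rangle_{\CC(\g,q)}=J_L(\ka_0)$ for every $P^k_+$-colored link $L$.
\item The characters of the tilting modules span $\C[P]^W$. For a tilting module $T$ and $\mu\in P^k_+$, we have $\chi_\mu([T])=\ch T(t_\mu)$, where $t_\mu\in\Hom(P,\C^\times)$ is given by $t_\mu(x)=e^{2\pi i(x\mid\mu+\rho)/\ka_0}$.
\end{enumerate}
\end{lm}

In (2), the order of $q^2$ is $r^\vee p$ in the principal case. In the coprincipal case it is $p$, which is then prime to $r^\vee$. The two alcoves of \cite{AP95,Saw06} are accordingly our two sets $P^k_+$.

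The following is the only comparison between $\hat\g$ and the quantum group that we use.

\begin{thm}[Drinfeld, Kazhdan--Lusztig]\label{thm:DKL}
For irrational $\ka$, the category $\OO_\ka$ is ribbon equivalent to the category of finite-dimensional type~$1$ modules over $U_{q_\ka}(\g)$, by an equivalence that preserves highest weights.
\end{thm}

More precisely, taking bottom degrees identifies $\OO_\ka$ with the Drinfeld category of $\g$-modules: \eqref{eq:assoc} becomes the KZ associator, and \eqref{eq:braiding} becomes the flip composed with $e^{\pi i\Omega/\ka}$, where $\Omega$ is the Casimir tensor. The equivalence of the Drinfeld category with the quantum group category is due to \cite{Dr90,KL}; see \cite[Section~1.4]{BK01}. A complete proof for every simple $\g$ is written out in \cite{NT11}. The two twists agree on simple objects.

\section{Link invariants of ordinary modules at admissible levels}\label{sec:links}
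In this section we show that $\Oord$ is a ribbon category with link invariants $J_L(\ka_0)$.

\subsection{Correlation functions}
For a word $w=(\la_1,\ldots,\la_n)$ in $P^k_+$ with $n\geq1$, put
\[
M_w=M_{\la_1}\bt(M_{\la_2}\bt(\cdots\bt M_{\la_n})),\qquad E_w=L(\la_1)\ot\cdots\ot L(\la_n).
\]
Let $\vac'$ be the functional on $V_\ka$ that takes the coefficient of the vacuum. It vanishes on the images of $L(-1)$ and of all $\xi(-m)$ with $m\geq1$. For $f\in\Hom_{\OO_\ka}(M_w,V_\ka)$ and real numbers $z_1>\cdots>z_n$, define $\psi_f(z)\in E_w^*$ by
\[
\psi_f(z)(u_1\ot\cdots\ot u_n)=\bigl\langle\vac',f\,\Y(u_1,z_1-z_n)\cdots\Y(u_{n-1},z_{n-1}-z_n)u_n\bigr\rangle.
\]
Let $\sigma_i$ denote the braiding of the $i$-th and $(i+1)$-st factors, with associators inserted. The following facts are standard; see \cite{HL99,HLZ}, and also \cite[Theorem~A]{LW2} for admissible levels.

\begin{lm}\label{lm:correlation}
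\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item The series $\psi_f$ converges absolutely and satisfies the KZ equations
\begin{equation}\label{eq:KZ}
\ka\,\partial_i\psi=\sum_{j\neq i}\frac{\psi\circ\Omega_{ij}}{z_i-z_j}.
\end{equation}
\item For the right unit $\mathsf r:M_{(w,0)}\to M_w$, we have $\psi_{f\circ\mathsf r}(z,z_{n+1})=\psi_f(z)$.
\item The function $\psi_{f\circ\sigma_i^{\pm1}}$ is obtained by continuing $\psi_f$ along a half-turn that exchanges $z_i$ and $z_{i+1}$, and then exchanging the two corresponding tensor factors. The path does not depend on $\ka$.
\end{enumerate}
\end{lm}
\begin{proof}
The Sugawara formula for $L(-1)$ and \eqref{eq:commutator} give \eqref{eq:KZ} for the formal series. Convergence follows because the system has regular singularities \cite{HL99}.

Since $\vac'$ vanishes on the image of $L(-1)$, applying $e^{xL(-1)}$ to the rightmost vector amounts to subtracting $x$ from the arguments of all the operators. Together with \eqref{eq:unit}, this proves (2).

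For (3), let $x=z_i-z_{i+1}$ be small and put $y_j=z_j-z_n$. If $i<n-1$, then \eqref{eq:assoc} replaces the $i$-th and $(i+1)$-st operators by $\Y(\Y(u_i,x)u_{i+1},y_{i+1})$. By \eqref{eq:braiding}, the braiding turns this into $\Y(\Y(u_{i+1},e^{\pi i}x)u_i,y_i)$. If $i=n-1$, the braiding replaces $\Y(u_{n-1},x)u_n$ by $\Y(u_n,e^{\pi i}x)u_{n-1}$ and each remaining argument $y_j$ by $z_j-z_{n-1}$. In both cases we obtain the expansion of $\psi_f$ near the diagonal, evaluated after the half-turn.
\end{proof}

Fix $\la\in P^k_+$ and a nonzero invariant functional $\epsilon_\la$ on $L(\la)\ot L(\la^*)$. Let $\zeta_\la$ be the invariant vector with $\epsilon_\la(\zeta_\la)=1$. By the symmetries of intertwining operators \cite{FHL}, the space
\[
\Hom(M_\la\bt M_{\la^*},V_\ka)\cong\Hom(M_\la,M_{\la^*}')
\]
is one-dimensional. For an element $e$ of this space and bottom-degree vectors $u,u'$, write
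\[
e\,\Y(u,x)u'=\sum_{d\geq0}a_d(u\ot u')\,x^{d-2h_\la},\qquad a_d\in\Hom_\g\bigl(L(\la)\ot L(\la^*),V_\ka(d)\bigr).
\]
With $a_d=0$ for $d<0$, formula \eqref{eq:commutator} gives
\begin{equation}\label{eq:recursion}
\xi(m)\,a_d(u\ot u')=a_{d-m}(\xi u\ot u'),\qquad\xi\in\g,\quad m\geq1.
\end{equation}
As $V_\ka$ is irreducible, no nonzero vector of positive degree is killed by all positive modes. Hence a solution of \eqref{eq:recursion} is determined by $a_0$. So is $e$, because the modules are generated by their bottom degrees. We may therefore define morphisms
\[
e_\la:M_\la\bt M_{\la^*}\to V_\ka,\qquad b_\la:V_\ka\to M_\la\bt M_{\la^*}
\]
by the conditions $a_0=\epsilon_\la$ and $e_\la\circ b_\la=\Id$.

\subsection{Continuity in the level}
Fix positive irrational numbers $\ka_1,\ka_2,\ldots$ converging to $\ka_0$. For $j\geq0$, let $a^j_d$ be the coefficients of $e_\la$ at $\ka=\ka_j$. If $j\geq1$, then $V_{\ka_j}=N$, so $a_d^j$ takes values in $N(d)$.

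\begin{lm}\label{lm:coefficients}
For each $d$, the maps $a_d^j$ have a limit $\tilde a_d$ as $j\to\infty$. The composite of $\tilde a_d$ with the quotient map $N\to V_{\ka_0}$ is $a^0_d$.
\end{lm}
\begin{proof}
We have $a_0^j=\epsilon_\la$ for all $j$. Let $d\geq1$, and assume convergence in lower degrees. The equations \eqref{eq:recursion} with $1\leq m\leq d$ form a finite linear system $T(\ka_j)a_d^j=y_j$, where $T(\ka)$ is polynomial in $\ka$ and the $y_j$ converge. By Lemma~\ref{lm:no-singular}, the map $T(\ka_0)$ has a left inverse $T'$. Then $T'T(\ka_j)\to\Id$. For large $j$ we get $a^j_d=(T'T(\ka_j))^{-1}T'y_j$, which converges.

The limits satisfy \eqref{eq:recursion} at $\ka_0$, and so do their images in $V_{\ka_0}$. By uniqueness, these images are the $a_d^0$.
\end{proof}

\begin{df}
A family of morphisms $f_j:M_w\to V_{\ka_j}$ in $\OO_{\ka_j}$, indexed by $j\geq0$, is {\bf convergent} if $\psi_{f_j}(z)\to\psi_{f_0}(z)$ for all $z$. A family $g_j:M_{w'}\to M_w$ is {\bf continuous} if $(f_j\circ g_j)$ is convergent whenever $(f_j)$ is.
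\end{df}

Along any compact path, a solution of \eqref{eq:KZ} depends continuously on $\ka$ and on its initial value. Hence it suffices to test convergence at one point $z$. For the same reason, Lemma~\ref{lm:correlation} shows that the families $\mathsf r^{\pm1}$ and $\sigma_i^{\pm1}$ are continuous.

\begin{prop}\label{prop:cups-caps}
Let $w$ be a word of length $n\geq0$ and let $\la\in P^k_+$. The following families are continuous:
\[
\Id\bt b_\la:M_{(w,0)}\to M_{(w,\la,\la^*)},\qquad\Id\bt e_\la:M_{(w,\la,\la^*)}\to M_{(w,0)}.
\]
\end{prop}
\begin{proof}
Fix $z=(z_1,\ldots,z_n)$ with $z_1>\cdots>z_n>1$. If $\psi$ solves \eqref{eq:KZ} for the word $(w,\la,\la^*)$, then $\phi(x)=x^{2h_\la}\psi(z,x,0)$ satisfies
\begin{equation}\label{eq:ODE}
\ka\,\phi'(x)=\phi(x)\circ\Bigl(\frac Ax+B(x)\Bigr),
\end{equation}
where
\[
A=\Omega_{n+1,n+2}+(\la\mid\la+2\rho),\qquad B(x)=\sum_{i=1}^n\frac{\Omega_{i,n+1}}{x-z_i}.
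\]
The function $B$ is holomorphic near the closed unit disc. The operator $A$ acts by $\frac12(\nu\mid\nu+2\rho)\geq0$ on the $L(\nu)$-isotypic component of the last two factors. In particular, $A(u\ot\zeta_\la)=0$ for $u\in E_w$. Choose a Hermitian norm on $E^*_{(w,\la,\la^*)}$ for which $\phi\mapsto\phi\circ A$ is self-adjoint, and hence positive semidefinite.

\smallskip
\noindent{\bf Step 1.} We treat $b_\la$. Let $f_j:M_{(w,\la,\la^*)}\to V_{\ka_j}$ be convergent, and let $\phi_j$ correspond to $\psi_{f_j}$. Then $\phi_j(x)\to\phi_0(x)$ for $0<x\leq1$.

The module $M_\la\bt M_{\la^*}$ is the direct sum of $b_\la(V_\ka)$ and modules $M_\nu$ with $h_\nu>0$. Thus $x^{2h_\la}\Y(u',x)u''$, for bottom-degree vectors $u',u''$, is the sum of $\epsilon_\la(u'\ot u'')b_\la(\vac)$ and terms with positive powers of $x$. By absolute convergence,
\begin{equation}\label{eq:leading}
\psi_{f_j\circ(\Id\bt b_\la)}(z,0)(u)=\lim_{x\to0^+}\phi_j(x)(u\ot\zeta_\la),\qquad u\in E_w.
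\end{equation}
It remains to see that this limit is uniform in $j$. Let $\beta$ bound $\|B(x)\|/\ka_j$ for all $j$ and all $0\leq x\leq1$. By \eqref{eq:ODE} and the positivity of $A$,
\[
\frac d{dx}\|\phi_j(x)\|^2\geq-2\beta\|\phi_j(x)\|^2.
\]
Hence $\|\phi_j(x)\|\leq e^\beta\|\phi_j(1)\|$ on $(0,1]$, and this is bounded independently of $j$. Since $A(u\ot\zeta_\la)=0$, equation \eqref{eq:ODE} now bounds the derivative of $\phi_j(x)(u\ot\zeta_\la)$ on $(0,1]$ independently of $j$. So the limit \eqref{eq:leading} is uniform, and it commutes with $j\to\infty$.

\smallskip
\noindent{\bf Step 2.} We treat $e_\la$. Define a linear map $\pi_z:N\to\End(E_w)$, independent of $\ka$, by
\[
\pi_z(\vac)=\Id,\qquad\pi_z(\xi(-m)a)=-\pi_z(a)\circ\sum_{i=1}^nz_i^{-m}\xi^{(i)},
\]
where $\xi^{(i)}$ acts on the $i$-th factor. Let $f:M_{(w,0)}\to V_\ka$ and $u=u_1\ot\cdots\ot u_n$. Moving negative modes to the left by \eqref{eq:commutator}, we obtain
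\[
\bigl\langle\vac',f\,\Y(u_1,z_1)\cdots\Y(u_n,z_n)a\bigr\rangle=\psi_f(z,0)(\pi_z(a)u),\qquad a\in N,
\]
where on the left $a$ stands for its image in $V_\ka$.

Now let $f_j:M_{(w,0)}\to V_{\ka_j}$ be convergent, and let $\phi_j$ correspond to $\psi_{f_j\circ(\Id\bt e_\la)}$. Then
\[
\phi_j(x)=\sum_{d\geq0}c_{j,d}\,x^d,\qquad c_{j,d}(u\ot u'\ot u'')=\psi_{f_j}(z,0)\bigl(\pi_z(a^j_d(u'\ot u''))u\bigr),
\]
with $\tilde a_d$ in place of $a_d^j$ when $j=0$. Each of these series has radius of convergence greater than $1$, and satisfies \eqref{eq:ODE} for $0<|x|\leq1$. By Lemma~\ref{lm:coefficients}, $c_{j,d}\to c_{0,d}$ for every $d$. We must show that $\phi_j(1)\to\phi_0(1)$.

Suppose that $s_j\phi_j(1)\to\eta$ along a subsequence, for some scalars $s_j$. By continuous dependence in \eqref{eq:ODE}, the functions $s_j\phi_j$ then converge uniformly on the unit circle. By the maximum principle, they converge uniformly on the closed disc. The limit has value $\eta$ at $1$, and its Taylor coefficients are $\lim s_jc_{j,d}$.

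If $\|\phi_j(1)\|$ were unbounded, we could apply this with $s_j=\|\phi_j(1)\|^{-1}\to0$. The limit would have $\|\eta\|=1$ and zero Taylor series, which is impossible. So $\phi_j(1)$ is bounded. Taking $s_j=1$ shows that each of its limit points is $\phi_0(1)$.
\end{proof}

By a {\bf closed diagram} we mean a formal composite, beginning and ending at the unit object, of morphisms $\Id\bt g\bt\Id$ between tensor products of the $M_\la$ with $\la\in P^k_+$. Here $g$ is one of $c^{\pm1}_{M_\la,M_\mu}$, $\theta^{\pm1}_{M_\la}$, $e_\la$ and $b_\la$. A closed diagram $\mathcal D$ has a value $\mathcal D(\ka)\in\C$ in each category $\OO_\ka$.

\begin{coro}\label{coro:closed}
For every closed diagram $\mathcal D$, we have $\mathcal D(\ka_j)\to\mathcal D(\ka_0)$.
\end{coro}
\begin{proof}
Each factor of $\mathcal D$ gives a continuous family. This was noted above for braidings, and it holds for twists because $e^{2\pi ih_\la}$ is continuous in $\ka$. By naturality of the braiding,
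\[
\Id_U\bt e_\la\bt\Id_{U'}=(\Id_{U\bt U'}\bt e_\la)\circ(\Id_U\bt c_{M_\la\bt M_{\la^*},U'}),
\]
and there is a similar identity for $b_\la$. The braiding in this formula is a product of the $\sigma_i$. So the remaining factors are continuous by Proposition~\ref{prop:cups-caps} and the continuity of $\mathsf r^{\pm1}$. Composing with the convergent family $\Id:M_{(0)}\to V_{\ka_j}$ proves the claim.
\end{proof}

\subsection{Rigidity and link invariants}
The rigidity in the next theorem is known \cite{Cre19,EP24,LW2}. We derive it again, since the proof also controls the normalization of the duality.

\begin{thm}\label{thm:links}
The category $\Oord$ is a ribbon fusion category, and $\langle L\rangle_{\Oord}=J_L(\ka_0)$ for every $P^k_+$-colored link $L$.
\end{thm}
\begin{proof}
For $\la\in P^k_+$, define scalars $s_\la,s'_\la,\tau_\la$, depending on $\ka$, by
\begin{gather*}
(\Id\bt e_{\la^*})(b_\la\bt\Id)=s_\la\Id_{M_\la},\qquad(e_{\la^*}\bt\Id)(\Id\bt b_\la)=s'_\la\Id_{M_{\la^*}},\\
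\tau_\la=e_{\la^*}\circ c_{M_\la,M_{\la^*}}\circ(\theta_{M_\la}\bt\Id)\circ b_\la.
\end{gather*}
All three are values of closed diagrams: for the first two, insert the left-hand side between $b_\la$ and $e_\la$. Also $\tau_\la(\ka_0)\neq0$, because the braiding is invertible and the unit has multiplicity one in $M_\la\bt M_{\la^*}$.

For $j\geq1$, the category $\OO_{\ka_j}$ is ribbon by Theorem~\ref{thm:DKL}, and its duality morphisms for $M_\la$ are multiples of $b_\la$ and $e_{\la^*}$. Hence $s_\la(\ka_j)=s'_\la(\ka_j)\neq0$, and $(b_\la,s_\la^{-1}e_{\la^*})$ is a duality. Computing the invariant of the $\la$-colored unknot $O_\la$ with this duality gives
\[
s_\la(\ka_j)\,J_{O_\la}(\ka_j)=\tau_\la(\ka_j).
\]
By Corollary~\ref{coro:closed} and Lemma~\ref{lm:QG}(1), we may let $j\to\infty$. We obtain $s_\la(\ka_0)=s'_\la(\ka_0)\neq0$. Thus $(b_\la,s_\la^{-1}e_{\la^*})$ is a duality in $\Oord$ as well. As $h_{\la^*}=h_\la$, the twist is a ribbon twist.

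For every $j\geq0$, the invariant of $L$ in $\OO_{\ka_j}$ is now the value of one fixed closed diagram, divided by a fixed product of the $s_\la(\ka_j)$. Therefore
\[
\langle L\rangle_{\Oord}=\lim_{j\to\infty}\langle L\rangle_{\OO_{\ka_j}}=\lim_{j\to\infty}J_L(\ka_j)=J_L(\ka_0),
\]
by Corollary~\ref{coro:closed}, Theorem~\ref{thm:DKL} and Lemma~\ref{lm:QG}(1), in this order.
\end{proof}

\section{Recognition of ribbon fusion categories by link invariants}\label{sec:recognition}
In this section we prove Theorem~\ref{thm:B}. Of the preceding material we use only Subsection~\ref{subsec:ribbon}. The letters $i,j,k,l,m$ now denote labels of simple objects.

\subsection{Structure tensors and their orbits}
Let $\B$ be a ribbon fusion category with simple objects $(X_i)_{i\in I}$, where $X_0=\vac$ and $X_{i^*}\cong X_i^*$. Let $N_{ij}^k$ be its fusion coefficients. Put
\begin{gather*}
H_{ij}^k=\C^{N_{ij}^k},\qquad G=\prod_{i,j,k}GL(H_{ij}^k),\\
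H_{(ij)k}^l=\bigoplus_mH_{ij}^m\ot H_{mk}^l,\qquad H_{i(jk)}^l=\bigoplus_mH_{jk}^m\ot H_{im}^l.
\end{gather*}
The group $G$ acts on the finite-dimensional space
\[
\mathcal W=\bigoplus_{i,j,k,l}\Bigl(\Hom(H_{(ij)k}^l,H_{i(jk)}^l)\oplus\Hom(H_{i(jk)}^l,H_{(ij)k}^l)\Bigr)\oplus\bigoplus_{i,j,k}\Hom(H_{ij}^k,H_{ji}^k).
\]

Choose a basis $\{\varphi_a\}$ of each space $\Hom(X_k,X_i\bt X_j)$, identifying it with $H_{ij}^k$. The associator, its inverse and the braiding then define a point
\[
x_\B=(\mathsf F,\mathsf F^{-1},\mathsf R)\in\mathcal W.
\]
Changing the bases moves $x_\B$ through its $G$-orbit.

Suppose that $\B'$ has the same labels and fusion coefficients, and that $x_{\B'}\in Gx_\B$. Then we can choose the bases so that $x_{\B'}=x_\B$. Matching these bases makes $X_i\mapsto X'_i$ a braided tensor equivalence.

For associators alone, the next lemma is due to Hagge and Titsworth \cite{HT15}, who also point out the braided version. We give a proof based on Ocneanu rigidity.

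\begin{lm}\label{lm:closed}
The orbit $Gx_\B$ is Zariski closed in $\mathcal W$.
\end{lm}
\begin{proof}
Let $y=(\mathsf F,\tilde{\mathsf F},\mathsf R)$ be a point of the closure. The pentagon identity and the identity $\tilde{\mathsf F}\mathsf F=\Id$ are closed conditions, so they hold at $y$. Thus $\mathsf F$ is an associator on the semisimple category $\B_y$ with simple objects $X_i$ and multiplicity spaces $H_{ij}^k$. We have $X_0\bt X_0\cong X_0$, and tensoring with $X_0$ on either side is an equivalence. Hence $\B_y$ is monoidal with unit $X_0$ \cite[Definition~2.1.1]{EGNO}.

We claim that $\B_y$ is rigid. Consider the block of $\mathsf F$ from $H_{ii^*}^0\ot H_{0i}^i$ to $H_{i^*i}^0\ot H_{i0}^i$, and the block of $\tilde{\mathsf F}$ in the opposite direction. Both spaces are one-dimensional, so the product of the two blocks is a $G$-invariant polynomial. Up to nonzero factors, the blocks are the two zigzag endomorphisms of $X_i$ formed from nonzero morphisms between $\vac$ and the products of $X_i$ with $X_{i^*}$. The polynomial is nonzero at $x_\B$, since $\B$ is rigid, and so it is nonzero at $y$. Hence all these zigzags are nonzero in $\B_y$. For a pair $\vac\to X_i\bt X_{i^*}$ and $X_{i^*}\bt X_i\to\vac$, rescale so that one zigzag is the identity. The other is then a nonzero idempotent on a simple object, and so it is also the identity. Thus $\B_y$ is a fusion category.

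An element $f\in\operatorname{Lie}G$ is a natural endomorphism $f_{X,Y}$ of $X\bt Y$ in $\B_y$. If it annihilates $y$, then, with associators suppressed,
\[
f_{X\bt Y,Z}+f_{X,Y}\bt\Id_Z=f_{X,Y\bt Z}+\Id_X\bt f_{Y,Z}.
\]
That is, $f$ is a Davydov--Yetter $2$-cocycle. The Davydov--Yetter cohomology of a fusion category over $\C$ vanishes in positive degrees \cite[Theorem~2.27]{ENO05}. So there are scalars $g_i$ such that $f$ acts on each $H_{ij}^k$ by $g_i+g_j-g_k$. Conversely, every $f$ of this form annihilates all of $\mathcal W$.

It follows that all points of the closure have stabilizers of the same dimension, and hence orbits of the same dimension. An orbit in the boundary of $Gx_\B$ would have smaller dimension, so the boundary is empty.
\end{proof}

\subsection{The recognition theorem}

\begin{assu}\label{ass:recognition}
Let $\B$ and $\B'$ be ribbon fusion categories with simple objects $(X_i)_{i\in I}$ and $(X'_i)_{i\in I}$, and suppose the following.
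\begin{enumerate}[label=(\arabic*)]
\item A map $\deg:I\to\Gamma$ to an abelian group is a grading of both categories.
\item The unit is the only transparent simple object of $\B$ of degree $0$.
\item We have $\langle L\rangle_\B=\langle L\rangle_{\B'}$ for every $I$-colored link $L$.
\end{enumerate}
\end{assu}

If $\B$ is modular, then (1) and (2) hold with $\Gamma=0$.

By (3), applied to framed unknots and Hopf links, the two categories have the same dimensions, twists and numbers $S_{ij}$. By Lemma~\ref{lm:S}, their transparent simple objects have the same labels. The unit of $\B'$ is transparent of degree $0$. Hence it has the same label as the unit of $\B$, and (2) holds for $\B'$ too.

For an object $Y$ of $\B$, define
\[
\Pi_Y=D^{-1}\sum_{j\in I}d_j\,(\Id_Y\bt\tr_{X_j})(c_{X_j,Y}\circ c_{Y,X_j})\in\End(Y),
\]
and likewise in $\B'$. Graphically, $\Pi_Y$ encircles $Y$ by a loop with the Kirby color $\omega=D^{-1}\sum_jd_j[X_j]$. The first assertion below is a graded form of the usual killing property.

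\begin{lm}\label{lm:killing}
Under Assumption~\ref{ass:recognition}, let $Y$ be an object of $\B$ or $\B'$ whose simple summands all have degree $0$. Then $\Pi_Y$ is the projection onto the $\vac$-isotypic component of $Y$. Moreover, $\B$ and $\B'$ have the same fusion coefficients.
\end{lm}
\begin{proof}
The morphism $\Pi_Y$ is natural in $Y$, and it acts on $X_i$ by $\chi_i(\omega)$. Since $[X_j]\omega=d_j\omega$ for all $j$, we have $\chi_i(\omega)=0$ unless $\chi_i$ is the dimension character, in which case $\chi_i(\omega)=1$. The first assertion follows from Lemma~\ref{lm:S} and condition (2).

If $\deg i+\deg j\neq\deg k$, then $N_{ij}^k=0$ in both categories. Otherwise $Y=X_i\bt X_j\bt X_k^*$ has degree $0$, and $N_{ij}^k=\dim\Hom(\vac,Y)=\tr\Pi_Y$. This is the same linear combination of link invariants in both categories.
\end{proof}

In particular, $x_\B$ and $x_{\B'}$ lie in the same space $\mathcal W$.

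\begin{prop}\label{prop:invariants}
Under Assumption~\ref{ass:recognition}, every $G$-invariant polynomial on $\mathcal W$ takes the same value at $x_\B$ and at $x_{\B'}$.
\end{prop}
\begin{proof}
The space $\mathcal W$ is a direct sum of tensor products of the spaces $H_{ij}^k$ and their duals. By the first fundamental theorem of invariant theory for general linear groups, the invariant polynomials are spanned by {\em complete contractions}. To form one, take a tensor product of finitely many components of the point of $\mathcal W$, match every factor $H_{ij}^k$ with a factor $(H_{ij}^k)^*$, leaving none unmatched, and contract. Fix a complete contraction $C$, with $s$ matched pairs of types $(i_t,j_t,k_t)$ for $1\leq t\leq s$. We may assume that all $N_{i_tj_t}^{k_t}$ are nonzero. Then each object $Y_t=X_{i_t}\bt X_{j_t}\bt X_{k_t}^*$ has degree $0$.

\smallskip
\noindent{\bf Step 1.} We express $C(x_\B)$ by ribbon graphs. Let $\varphi^a:X_i\bt X_j\to X_k$ be the basis dual to $\varphi_a$, so that $\varphi^a\varphi_b=\delta_{ab}\Id$. With associators suppressed, the entries of $\mathsf F$, $\mathsf F^{-1}$ and $\mathsf R$ are, respectively,
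\begin{gather*}
d_l^{-1}\tr\bigl(\varphi^{b'}(\Id\bt\varphi^{a'})(\varphi_a\bt\Id)\varphi_b\bigr),\qquad
d_l^{-1}\tr\bigl(\varphi^{b'}(\varphi^{a'}\bt\Id)(\Id\bt\varphi_a)\varphi_b\bigr),\\
d_k^{-1}\tr\bigl(\varphi^{a'}c_{X_i,X_j}\varphi_a\bigr).
\end{gather*}
Each trace is the value of a closed ribbon graph, and a product of traces is the value of a disjoint union. Upper indices belong to the factors $H_{ij}^k$, and lower indices to their duals. Therefore
\[
C(x_\B)=\gamma\sum_{a_1,\ldots,a_s}\bigl\langle\Theta(a_1,\ldots,a_s)\bigr\rangle_\B.
\]
Here $\gamma$ is a monomial in the $d_i^{-1}$, and $\Theta$ is a closed ribbon graph with $2s$ coupons, colored by $\varphi_{a_t}$ and $\varphi^{a_t}$ for $1\leq t\leq s$.

\smallskip
\noindent{\bf Step 2.} We remove the coupons. In each of the coupons $\varphi_{a_t}$ and $\varphi^{a_t}$, bend the leg colored by $k_t$ to the right. This replaces them by coupons
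\[
\hat\varphi_{a_t}:\vac\to Y_t,\qquad\hat\varphi^{a_t}:Y_t\to\vac,\qquad\text{with}\quad\hat\varphi^a\hat\varphi_b=\tr(\varphi^a\varphi_b)=d_{k_t}\delta_{ab}.
\]
The $\hat\varphi_a$ form a basis of $\Hom(\vac,Y_t)$. So Lemma~\ref{lm:killing} gives
\begin{equation}\label{eq:contraction}
\sum_a\hat\varphi_a\circ\hat\varphi^a=d_{k_t}\Pi_{Y_t}.
\end{equation}
By an isotopy of $\R^3$, move $\hat\varphi_{a_1},\ldots,\hat\varphi_{a_s}$ to the bottom of the picture and $\hat\varphi^{a_1},\ldots,\hat\varphi^{a_s}$ to the top, each in this order. Between the two rows lies an $I$-colored framed tangle without coupons. Let $T\in\End(Y_1\bt\cdots\bt Y_s)$ be its value. By \eqref{eq:contraction} and the cyclicity of the trace,
\begin{align*}
C(x_\B)&=\gamma\sum_{a_1,\ldots,a_s}(\hat\varphi^{a_1}\bt\cdots\bt\hat\varphi^{a_s})\circ T\circ(\hat\varphi_{a_1}\bt\cdots\bt\hat\varphi_{a_s})\\
&=\gamma\,d_{k_1}\cdots d_{k_s}\tr\bigl(T\circ(\Pi_{Y_1}\bt\cdots\bt\Pi_{Y_s})\bigr).
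\end{align*}
The last trace is the invariant of a link: the closure of the tangle, together with $s$ loops colored by $\omega$. This link and the monomial $\gamma$ depend only on $C$. The same formula therefore computes $C(x_{\B'})$, and Assumption~\ref{ass:recognition}(3) gives $C(x_\B)=C(x_{\B'})$.
\end{proof}

\begin{thm}\label{thm:recognition}
Under Assumption~\ref{ass:recognition}, there is a ribbon equivalence $F:\B\to\B'$ with $F(X_i)\cong X'_i$ for all $i\in I$.
\end{thm}
\begin{proof}
The orbits of $x_\B$ and $x_{\B'}$ are closed by Lemma~\ref{lm:closed}. Since $G$ is reductive, distinct closed orbits are separated by an invariant polynomial \cite[Corollary~1.2]{MFK}. By Proposition~\ref{prop:invariants}, the two orbits coincide. This gives a braided tensor equivalence that preserves the labels. It is a ribbon equivalence because $X_i$ and $X_i'$ have the same twist.
\end{proof}

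\begin{remark}
Condition (2) cannot be omitted. In the representation category of a finite group, the invariant of a link is the product of the dimensions of its colors. So the dihedral and quaternion groups of order $8$ have the same link invariants, although their categories are inequivalent.
\end{remark}

\section{Ribbon equivalence between \texorpdfstring{$\Oord$}{O} and the quantum group category}\label{sec:main}
We return to a simple Lie algebra $\g$ and an admissible level $\ell$. It remains to verify Assumption~\ref{ass:recognition}(2) for $\CC(\g,q)$.

\subsection{Transparent objects}
The modularity of quantum group categories has been studied in \cite{Bru00,Row06,Saw06}. We need a statement that covers all our roots of unity, so we prove it directly. Consider the $W$-stable lattice
\[
Z_\ell=\{y\in P:vy\in Q^\vee\}.
\]
It contains $Q_\ell$ by \eqref{eq:lattices}.

\begin{lm}\label{lm:transparent}
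Let $\mu\in P^k_+$. Then $L_q(\mu)$ is transparent if and only if $\mu+\rho\in W\rho+pZ_\ell$. Moreover, if $y\in Z_\ell$ and $py\in Q$, then $y\in Q_\ell$.
\end{lm}
\begin{proof}
By Lemmas~\ref{lm:S} and~\ref{lm:QG}(3), the object $L_q(\mu)$ is transparent if and only if every element of $\C[P]^W$ takes the same value at $t_\mu$ and $t_0$. This says that $t_\mu\in Wt_0$, or equivalently that $\mu+\rho\in W\rho+\ka_0Q^\vee$. So it suffices to show that $P\cap\ka_0Q^\vee=pZ_\ell$. For $y\in\h$, the vector $py$ lies in $P\cap\ka_0Q^\vee$ exactly when $py\in P$ and $vy\in Q^\vee$. Since $\gcd(p,v)=1$, this is equivalent to $y\in Z_\ell$.

If $y\in Z_\ell$ and $py\in Q$, then $y\in Q$, because $vy\in Q$ as well. This proves the last assertion in the coprincipal case. In the principal case both $r^\vee y$ and $vy$ lie in $Q^\vee$, and hence so does $y$.
\end{proof}

\begin{prop}\label{prop:transparent}
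\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item If $\mu\in P^k_+\cap Q$ and $L_q(\mu)$ is transparent, then $\mu=0$.
\item The category $\CC(\g,q)$ is modular if and only if $Z_\ell=Q_\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L_q(\mu)$ be transparent, and write $\mu+\rho=w\rho+py$ with $y\in Z_\ell$. Then $\mu\equiv py\pmod Q$. If $\mu\in Q$, or if $Z_\ell=Q_\ell$, then $y\in Q_\ell$ by Lemma~\ref{lm:transparent}. As $(\mu\mid\vt^\vee)\leq k$, Lemma~\ref{lm:alcove} gives $\mu=0$. This proves (1) and one direction of (2).

Conversely, let $y\in Z_\ell\setminus Q_\ell$. The walls of the affine reflection group $W\ltimes pQ_\ell$ are given by $(x\mid\beta)\in p\Z$, where $\beta$ runs over $\Delta$ in the principal case and over $\Delta^\vee$ in the coprincipal case. The weights in its open fundamental alcove form the set $\rho+P^k_+$.

We have $(y\mid\beta)\in\Z$ for all these $\beta$. In the coprincipal case this holds because $y\in P$. In the principal case $r^\vee y$ and $vy$ lie in $P^\vee$, so $y\in P^\vee$. Since $\rho$ lies on no wall, neither does $\rho+py$. It is therefore conjugate to $\mu+\rho$ for some $\mu\in P^k_+$. By Lemma~\ref{lm:transparent}, the object $L_q(\mu)$ is transparent and $\mu\equiv py\not\equiv0\pmod Q$. So $\CC(\g,q)$ is not modular.
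\end{proof}

\subsection{The main theorem and consequences}

\begin{thm}\label{thm:main}
Let $\g$ be a simple Lie algebra, let $\ell$ be an admissible level, and let $q=e^{\pi i/(r^\vee(\ell+h^\vee))}$.
\begin{enumerate}[label=(\arabic*)]
\item There is a ribbon equivalence $F:\Oord\to\CC(\g,q)$ with $F(\Lh\la)\cong L_q(\la)$ for all $\la\in P^k_+$.
\item Let $\B'$ be a ribbon fusion category with simple objects $(X'_\la)_{\la\in P^k_+}$, graded by $\deg\la=\la+Q\in P/Q$. If $\langle L\rangle_{\B'}=J_L(\ka_0)$ for all $P^k_+$-colored links $L$, then there is a ribbon equivalence $\B'\to\Oord$ sending each $X'_\la$ to $\Lh\la$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\B=\CC(\g,q)$, which is graded by $P/Q$, and let $\B'$ be as in (2). By Proposition~\ref{prop:transparent}(1) and Lemma~\ref{lm:QG}(2), this pair satisfies Assumption~\ref{ass:recognition}. Theorem~\ref{thm:recognition} gives a ribbon equivalence $\B'\simeq\CC(\g,q)$ that preserves the labels.

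Both parts follow once we know that $\Oord$ is such a category $\B'$. By Theorem~\ref{thm:links}, it is a ribbon fusion category with link invariants $J_L(\ka_0)$. The module $\Lh\la\bt\Lh\mu$ is spanned by the coefficients of $\Y$, so its $\h$-weights lie in $\la+\mu+Q$. Thus $\Oord$ has the required grading.
\end{proof}

\begin{coro}\label{coro:modularity}
If $\ell$ is principal, then $\Oord$ is modular if and only if $\gcd(v,|P/Q|)=1$. If $\ell$ is coprincipal, then $\Oord$ is modular if and only if $\g$ has type $F_4$ or $G_2$, or $\g$ has type $B_n$ with $n$ odd and $v\equiv2\pmod4$.
\end{coro}
\begin{proof}
By Theorem~\ref{thm:main} and Proposition~\ref{prop:transparent}(2), we must decide when $Z_\ell=Q_\ell$. In the principal case we have seen that $Z_\ell\subseteq P^\vee$. So $Z_\ell/Q_\ell$ is the $v$-torsion subgroup of $P^\vee/Q^\vee$, and the latter group has order $|P/Q|$.

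Now let $\ell$ be coprincipal, so that $Q_\ell=Q$. In types $F_4$ and $G_2$ we have $P=Q$. In type $C_n$ the number $v$ is even and $Q^\vee=2P$, so $Z_\ell=P\neq Q$. In type $B_n$ we have $Q=\Z^n$, and $Q^\vee$ consists of the vectors with even coordinate sum. The nonzero class in $P/Q$ is represented by $y=(\frac12,\ldots,\frac12)$. Here $v$ is even, and $vy\notin Q^\vee$ exactly when $nv/2$ is odd.
\end{proof}

Liu and Wang observed that the list of non-modular cases in \cite[Conjecture~1.2]{CHY18} is incomplete in type $A$ \cite{LW1}. Corollary~\ref{coro:modularity} gives the correct list in all types. For example, $\Oord$ is not modular for $E_6$ when $3\mid v$, nor for $\mathfrak{so}_{4m+3}$ when $4\mid v$.

\end{document}
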